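\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
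\newcommand{\cV}{\mathcal{V}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\sy}[1]{\|#1\|_{\mathrm{sym}}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{A necessary and sufficient condition for Gevrey well-posedness of the inviscid hydrostatic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the data near which the inviscid, non-diffusive hydrostatic equations with a free surface are well posed in the $\frac1s$-Gevrey class, for $s<1$ close to $1$. The condition is that every vertical column of the datum lies in the interior of the set of spectrally stable shear flows. The result holds in two and three dimensions, with or without rotation, and for any piecewise smooth density profile. It requires no convexity, no monotonicity and no lower bound on the Richardson number. In particular, the problem is well posed on open sets of three-dimensional stratified data whose Richardson number is arbitrarily small. The proof adapts the Fourier space method with a decreasing radius of regularity, used in \cite{Dec} for the Vlasov-Navier-Stokes system, to a system whose symbol is an operator on an infinite-dimensional space.
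\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Setting of the problem and historical context}

We study the hydrostatic Euler equations for a heterogeneous fluid with a free surface:
\begin{equation}\label{H}
\left\{\begin{aligned}
&\pa_t h+\nabla_x\cdot(hu)=0,\\
&\pa_t u+(u\cdot\nabla_x)u+fu^\perp+\varrho^{-1}\nabla_x\cK h=0,\\
&(h,u)|_{t=0}=(h^\ini,u^\ini),
\end{aligned}\right.
\qquad (x,r)\in\TT^d\times[0,1],
\end{equation}
where $d\in\{1,2\}$ is the horizontal dimension and
\[
\cK h(r):=\int_0^1\varrho(\max(r,r'))\,h(r')\ud r' .
\]
The variable $r$ labels material surfaces, from the flat bottom $r=0$ to the free surface $r=1$. The surface with label $r$ has height $\int_0^r h$, density $\varrho(r)$ and horizontal velocity $u\in\RR^d$. Gravity is normalized to $1$, and $f\in\RR$ is the Coriolis parameter, with $f=0$ if $d=1$. The function $\cK h$ is the sum of the hydrostatic pressure $\int_r^1\varrho h$ and of $\varrho(r)\int_0^rh$.

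The interval $[0,1]$ is divided into finitely many \emph{layers}, and $\varrho$ is a given function, smooth and positive on the closure of each layer. For constant $\varrho$ one obtains Benney's long wave equations \cite{Ben}. For strictly decreasing $\varrho$ one obtains the continuously stratified model of \cite{BD} without diffusivity. Jumps of $\varrho$ describe internal interfaces.

Hydrostatic equations lose one horizontal derivative in the energy estimates. They can be solved for analytic data, with a rigid lid \cite{KTVZ} or a free surface \cite{IKZ}. Without analyticity, the answer depends on the stability of shear flows. For a homogeneous fluid under a rigid lid, unstable profiles cause ill-posedness \cite{Ren,HKN,ILT}, whereas convex profiles give well-posedness in two dimensions \cite{Bre,MW}. For Benney's equations, Teshukov \cite{Tes} viewed the system as a first order system with operator coefficients and introduced a corresponding notion of hyperbolicity.

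Much less is known for stratified fluids. The theorem of Miles and Howard \cite{Mil,How} excludes growing modes when the Richardson number
\[
\mathrm{Ri}:=\frac{-\varrho'\,h}{\varrho\,|\pa_ru|^2}
\]
is everywhere at least $\frac14$. Bianchini and Duch\^ene \cite{BD} proved Sobolev well-posedness after adding a thickness diffusivity, and Fradin \cite{Fra} treated the non-hydrostatic equations. Bianchini, Coti Zelati and Ertzbischoff \cite{BCZE} proved ill-posedness of the rigid-lid Boussinesq model near certain profiles that violate the Miles-Howard condition. They ask whether this happens for all such profiles. They also conjecture that the Miles-Howard condition plays the role that the Penrose condition plays for singular Vlasov equations \cite{HKR}. To our knowledge, the literature contains no well-posedness result for the non-diffusive, continuously stratified hydrostatic equations outside the analytic class.

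The problem considered here is to decide exactly where analyticity can be dispensed with. We solve it for \eqref{H} in Gevrey classes. The answer is a spectral condition, which is strictly weaker than $\mathrm{Ri}>\frac14$.

\subsection{Notations, definitions and preliminaries}

An integer $k\geq1$ is fixed. In the variable $r$, the space $H^j$ is the direct sum of the Sobolev spaces of the layers. Thus $H^k$ is an algebra. We set $X:=H^k([0,1];\RR^{1+d})$, denote its complexification by $X_\CC$, and call an element $U=(h,u)$ of $X$ a \emph{column}. For $\xi\in\RR^d$, define a bounded operator on $X_\CC$ by
\[
A(U,\xi)\begin{pmatrix}\theta\\ v\end{pmatrix}:=
\begin{pmatrix}(\xi\cdot u)\theta+h\,\xi\cdot v\\ (\xi\cdot u)v+\varrho^{-1}(\cK\theta)\,\xi\end{pmatrix}.
\]
We write $A(U,\xi)=\xi_jA_j(U)$, with summation over $j$, and $A_j(U)=A_j(0)+A_j'(U)$. The map $A_j'$ is linear, and we extend it to $U\in X_\CC$. With $LU:=(0,fu^\perp)$, system \eqref{H} becomes
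\[
\pa_tU+\cN(U)=0,\qquad \cN(U):=A_j(U)\pa_jU+LU,
\]
for a function $U(t,x)$ with values in $X$.

\begin{definition}[Stable columns]
A column $U$ with $\inf h>0$ is \emph{stable} if the spectrum of $A(U,\omega)$ is real for every unit vector $\omega\in\RR^d$. We denote by $\cS$ the set of stable columns and by $\cS^\circ$ its interior in $X$.
\end{definition}

Equivalently, the hydrostatic Taylor-Goldstein problem for the shear flow $U$ has no growing mode in any horizontal direction; see Lemma \ref{lem:red} and \eqref{TG}.

\begin{definition}[$\frac1s$-Gevrey classes]
For $s\in(0,1]$, $a\geq0$, $\sigma\in\RR$ and $U:\TT^d\to X$ with Fourier coefficients $\hat U(\xi)$, let
\[
\|U\|_{a,\sigma,s}^2:=\sum_{\xi\in\ZZ^d}\jp{\xi}^{2\sigma}e^{2a|\xi|^s}\|\hat U(\xi)\|_{X_\CC}^2,
\qquad \jp\xi:=(1+|\xi|^2)^{1/2}.
\]
We denote by $\cG^s_a$ the space of real functions with $\|U\|_{a,0,s}<\infty$.
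\end{definition}

Only the finite regularity $H^k$ is required in the vertical variable. We also use the analytic norm
\[
[U]_\lambda:=\sum_{\xi}\jp\xi^6e^{\lambda|\xi|}\|\hat U(\xi)\|_{X_\CC},
\]
and we write $P_R$ for the projection on the frequencies $|\xi|\leq R$.

\begin{definition}[Well-posedness]\label{def:wp}
Let $s\in(0,1)$, $a>0$ and $U^\ini\in\cG^s_a$. System \eqref{H} is \emph{well posed in $\cG^s_a$ near $U^\ini$} if there are a neighborhood $\cV$ of $U^\ini$ in $\cG_a^s$ and constants $T,a',C>0$, $\alpha\in(\frac12,1)$ with the following properties.
\begin{enumerate}
\item Every datum in $\cV$ gives a solution in $C([0,T];\cG^s_{a'})$. On every subinterval $[0,T']$, it is the only solution in this class.
\item Any two of these solutions satisfy
\begin{equation}\label{holder}
\sup_{t\leq T}\|U(t)-\tilde U(t)\|_{H^2(\TT^d;X)}\leq C\|U(0)-\tilde U(0)\|_{a,0,s}^\alpha .
\end{equation}
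\end{enumerate}
\end{definition}

\subsection{Main results}

\begin{theorem}[Gevrey well-posedness]\label{thm:wp}
There is $s_*\in(0,1)$, depending only on $k$, such that the following holds. Let $s\in(s_*,1)$, $a>0$ and $U^\ini\in\cG_a^s$, and assume that $U^\ini(x)\in\cS^\circ$ for all $x\in\TT^d$. Then \eqref{H} is well posed in $\cG_a^s$ near $U^\ini$, and \eqref{holder} holds for every $\alpha<1$.
\end{theorem}

\begin{theorem}[Ill-posedness]\label{thm:ip}
Let $s\in(0,1)$, $a>0$ and $U^\ini\in\cG_a^s$ with $\inf h^\ini>0$. If $U^\ini(x_0)\notin\cS^\circ$ for some $x_0$, then \eqref{H} is not well posed in $\cG_a^s$ near $U^\ini$.
\end{theorem}

\begin{corollary}[Sharp criterion]
Let $s\in(s_*,1)$, $a>0$ and $U^\ini\in\cG_a^s$ with $\inf h^\ini>0$. System \eqref{H} is well posed in $\cG^s_a$ near $U^\ini$ if and only if $U^\ini(\TT^d)\subset\cS^\circ$.
\end{corollary}

The next result shows that the criterion contains the strict Miles-Howard condition and goes well beyond it.

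\begin{theorem}[Stable columns at all Richardson numbers]\label{thm:ex}
Let $k\geq3$ and $d\in\{1,2\}$, and assume that there is a single layer.
\begin{enumerate}
\item Every column with $h>0$ and $\varrho|\pa_ru|^2<-4\varrho'h$ on $[0,1]$ belongs to $\cS^\circ$.
\item For every $\gamma\geq1$ there is $\beta_0\in(0,\frac12)$ such that, if $\varrho=1-\beta r$ with $0<\beta\leq\beta_0$, the column $h=1$, $u=\gamma\sqrt\beta\,r\,e_1$ belongs to $\cS^\circ$. Its Richardson number is everywhere smaller than $2\gamma^{-2}$.
\end{enumerate}
\end{theorem}

\noindent\textbf{Comments.}
\begin{enumerate}
\item The data in Theorem \ref{thm:wp} may be large. They may have critical points and inflection points in $r$, and they may contain compactly supported perturbations in $x$.
\item By Theorem \ref{thm:ex}, violating the Miles-Howard condition does not by itself cause ill-posedness. For \eqref{H} in Gevrey classes, the analogue of the Penrose condition is $U\in\cS^\circ$.
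\item The exponent $s_*$ can be computed from the proof. It is close to $1$ and we have not tried to optimize it. We make no claim about Sobolev data or about the rigid lid, which are the setting of the questions in \cite{BCZE}.
\end{enumerate}

\subsubsection*{Idea of the proof and outline of the paper}

Our starting point is the method of Dechicha \cite{Dec}, which goes back to \cite{LO,KV}. One estimates $\jp{D}^\sigma e^{\lambda(t)|D|^s}U$. The commutator between this multiplier and the coefficients loses derivatives, but it carries a factor $\lambda$. It is therefore absorbed when $\lambda$ decreases at a rate proportional to $\lambda$. In \cite{Dec} this works because transport is skew-adjoint. Here $A$ is not symmetric, and we only know where its spectrum lies.

Section \ref{sec:spec} turns this qualitative information into an estimate. Real perturbations of $(h,u)$ produce all small \emph{complex} perturbations of the Taylor-Goldstein potential. A Fredholm determinant therefore has no zero in a complex ball, and its second derivative controls the square of the Green function. It follows that $e^{-i\tau A}$ grows at most polynomially.

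In Section \ref{sec:gev} we run the method of \cite{Dec} with $s=1$ and $\lambda(t)=\eps e^{-Kt}$. We keep the commutator inside the symbol, and we replace the norm by a Lyapunov energy. Perturbations are then amplified by at most $\exp(\eps^{-N})$, on a time interval independent of $\eps$. Gevrey data are approximated by analytic data at a faster rate, which gives existence. The converse follows by testing against approximate solutions of the transposed equation. Theorem \ref{thm:ex} is proved in the Appendix.

Several ingredients have finite-dimensional ancestors. Gevrey well-posedness of weakly hyperbolic systems is due to Bronshtein \cite{Bro} and, in the nonlinear case, to Kajitani \cite{Kaj}. These theorems depend on the multiplicity of the characteristics, and they do not apply to an operator with continuous spectrum. The Lyapunov energy is modeled on the symmetrizer of Colombini, Nishitani and Rauch \cite{CNR}. Approximation by analytic functions in shrinking strips is a device of Moser \cite{Mos}. Theorem \ref{thm:ip} is a result of Lax-Mizohata type \cite{Lax,Miz,Met}.

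\section{Spectral estimates}\label{sec:spec}

This section is devoted to the following bound, which is the only consequence of stability used in the existence proof.

\begin{proposition}[Polynomial growth]\label{prop:group}
There is an integer $m$, depending only on $k$, with the following property. For every compact set $\cC\subset\cS^\circ$ there are $\delta,C_0>0$ such that
\begin{equation}\label{group}
\big\|e^{-i\tau A(U,\omega)}\big\|\leq C_0\jp\tau^m e^{C_0\tau\|\im U\|_X}
\end{equation}
for all $\tau\geq0$, all unit vectors $\omega$ and all $U\in X_\CC$ with $\dist(U,\cC)\leq\delta$.
\end{proposition}

\subsection{Reduction to a Fredholm determinant}

On each layer we have $(\cK\theta)'=\varrho'\int_0^r\theta$. Hence $\cK$ maps $H^j$ to $H^{j+2}$ for all $j\geq0$, and it is of trace class on $L^2(0,1)$. For a complex function $q\in L^\infty$, let
\[
\Delta(q):=\det(I-q\cK).
\]
We use the standard properties of Fredholm determinants \cite[Chapters 3 and 5]{Sim}. The determinant is multiplicative, and $\det(I-T)$ is holomorphic in $T$ for the trace norm $\|\cdot\|_1$. It vanishes exactly when $I-T$ is not injective, and $|\det(I-T)|\leq e^{\|T\|_1}$. For small $T$ its logarithm is $-\sum_{n\geq1}\frac1n\tr T^n$. In particular,
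\begin{equation}\label{detup}
\log|\Delta(q)|\leq C\|q\|_\infty .
\end{equation}
Given a column $U$, a unit vector $\omega$ and $z\notin\RR$, we set
\[
w:=\omega\cdot u,\qquad q_z:=\frac{h}{\varrho\,(w-z)^2}.
\]

\begin{lemma}[Non-real spectrum]\label{lem:red}
A point $z\notin\RR$ belongs to the spectrum of $A(U,\omega)$ if and only if $\Delta(q_z)=0$. The non-real spectrum is discrete in $\CC\setminus\RR$ and invariant under conjugation.
\end{lemma}

\begin{proof}
The equation $(A(U,\omega)-z)(\theta,v)=(\theta_0,v_0)$ is equivalent to
\begin{equation}\label{reduced}
\theta-q_z\cK\theta=\frac{\theta_0}{w-z}-\frac{h\,\omega\cdot v_0}{(w-z)^2},
\qquad v=\frac{v_0-\varrho^{-1}(\cK\theta)\,\omega}{w-z}.
\end{equation}
The operator $q_z\cK$ is compact on $H^k$, and every $L^2$ solution of $\theta=q_z\cK\theta$ lies in $H^k$. The first claim follows from the Fredholm alternative. The function $z\mapsto\Delta(q_z)$ is holomorphic and tends to $1$ as $|\im z|\to\infty$, so its zeros are isolated. The symmetry holds because $A(U,\omega)$ is a real operator.
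\end{proof}

\subsection{Resolvent estimates near a stable column}

Fix $U_0\in\cS^\circ$. Choose $\delta_0>0$ such that the ball $B(U_0,2\delta_0)$ of $X$ lies in $\cS$ and $h$ is bounded below by a positive constant on it. Let $R_*\geq1+2\|A(U,\omega)\|$ for all $U$ in this ball and all $\omega$. In this subsection,
\[
U\in B(U_0,\delta_0),\qquad |\re z|\leq R_*,\qquad y:=\im z\in(0,1],\qquad q:=q_z .
\]
All constants are independent of $U$, $\omega$ and $z$.

\begin{lemma}[Complex perturbations of the potential]\label{lem:pert}
There is $c_0>0$ such that $\Delta(q+p)\neq0$ for every complex $p\in H^k$ with $\|p\|_{H^k}\leq c_0y$.
\end{lemma}

\begin{proof}
Let $\zeta_0:=(w-z)/\sqrt h$, so that $1/q=\varrho\zeta_0^2$ is bounded in $H^k$. For small $c_0$ we may define $\zeta:=\zeta_0(1+p/q)^{-1/2}$ by the binomial series. Then
\[
\frac1{\varrho\zeta^2}=q+p,\qquad \|\zeta-\zeta_0\|_{H^k}\lesssim\|p\|_{H^k}.
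\]
We have $-\im\zeta_0/y=h^{-1/2}$, so $-\im\zeta/y=h^{-1/2}+O(c_0)$ in $H^k$. Define real functions by
\[
\tilde h^{-1/2}:=-\frac{\im\zeta}{y},\qquad \tilde w:=\re z+\tilde h^{1/2}\re\zeta,\qquad \tilde u:=u+(\tilde w-w)\omega .
\]
The column $(\tilde h,\tilde u)$ is at distance $O(c_0)$ from $U$, hence it is stable if $c_0$ is small. Since $(\tilde w-z)/\tilde h^{1/2}=\zeta$, its potential at $z$ is $q+p$. We conclude by Lemma \ref{lem:red}.
\end{proof}

\begin{lemma}[Green function]\label{lem:green}
The operator $G:=\cK(I-q\cK)^{-1}$ has an integral kernel $g$ with $\sup|g|\lesssim y^{-2k-4}$.
\end{lemma}

\begin{proof}
\textbf{Lower bound for the determinant.} The function $z'\mapsto\Delta(q_{z'})$ has no zero in the upper half-plane. By \eqref{detup}, for a suitable $C$, the function
\[
\phi(z'):=Cy^{-2}-\log|\Delta(q_{z'})|
\]
is positive and harmonic on $\{\im z'>y/2\}$. For a fixed large $Y$ we have $|\Delta(q_{z'})|\geq\frac12$ on $\{\im z'=Y\}$, so $\phi\lesssim y^{-2}$ there. Harnack's inequality in a half-plane gives $\phi(z)\leq\frac{2Y}{y}\phi(\re z+iY)$. Therefore
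\begin{equation}\label{detlow}
\log|\Delta(q)|\geq-Cy^{-3}.
\end{equation}

\noindent\textbf{Weak bound for $g^2$.} The kernel $\kappa(r,r'):=\varrho(\max(r,r'))$ of $\cK$ is symmetric, and it is Lipschitz on each product of two layers. Since $G=\cK+\cK(q+qGq)\cK$, the operator $G$ has a kernel $g$ that is continuous on the closure of each such product. Since $G=(I-\cK q)^{-1}\cK$ as well, we have $g(r,r')=g(r',r)$.

By Lemma \ref{lem:pert}, the function
\[
\Phi(p):=\log\frac{\Delta(q+p)}{\Delta(q)}=\log\det(I-pG),\qquad \Phi(0)=0,
\]
is holomorphic on the ball $\|p\|_{H^k}<c_0y$. By \eqref{detup} and \eqref{detlow}, $\re\Phi\leq Cy^{-3}$ there. The quadratic term of $\Phi$ is $-\frac12\tr(pGpG)$. The Borel-Carath\'eodory inequality on complex lines bounds it by $Cy^{-5}\|p\|_{H^k}^2$. After polarization, and by the symmetry of $g$, we obtain
\begin{equation}\label{g2}
\Big|\iint p_1(r)\,p_2(r')\,g(r,r')^2\ud r\ud r'\Big|\lesssim y^{-5}\|p_1\|_{H^k}\|p_2\|_{H^k}.
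\end{equation}

\noindent\textbf{Pointwise bound.} Let $g_*$ be a value of $g$ of maximal modulus. We may assume $|g_*|\geq1$. The identity $G=\cK+\cK qG$ reads
\[
g(r,r')=\kappa(r,r')+\int_0^1\kappa(r,r'')q(r'')g(r'',r')\ud r'' .
\]
So $g$ is Lipschitz in $r$ on each layer, with constant $Cy^{-2}|g_*|$. By symmetry the same holds in $r'$. Hence there is a square $I_1\times I_2$ of side $cy^2$, contained in a product of layers, on which $|g-g_*|\leq\frac14|g_*|$. On this square, $|g^2-g_*^2|\leq\frac9{16}|g_*|^2$. Take $p_i\geq0$ supported in $I_i$, with $\int p_i=1$ and $\|p_i\|_{H^k}\lesssim y^{-2k-1}$. Then \eqref{g2} gives $\frac7{16}|g_*|^2\lesssim y^{-4k-7}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:group}}

\textbf{Real columns.} We keep the notation of the previous subsection. The chain rule gives $\|(w-z)^{-1}\|_{H^k}\lesssim y^{-k-1}$ and $\|q\|_{H^k}\lesssim y^{-k-2}$. From $G=\cK+\cK qG$ we get
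\[
\|G\theta\|_{H^{j+1}}\lesssim\|\theta\|_{H^k}+y^{-k-2}\|G\theta\|_{H^j},\qquad 0\leq j<k .
\]
Starting from Lemma \ref{lem:green} for $j=0$, we find that $(I-q\cK)^{-1}=I+qG$ is bounded on $H^k$ by a power of $1/y$ that depends only on $k$. By \eqref{reduced} and conjugation,
\[
\|(A(U,\omega)-z)^{-1}\|\lesssim|\im z|^{-m}\qquad\text{for }|\re z|\leq R_*,\quad 0<|\im z|\leq1,
\]
with $m=m(k)$. The resolvent is also bounded on the lines $|\re z|=R_*$. We apply Cauchy's formula on the rectangle with vertices $\pm R_*\pm i\jp\tau^{-1}$ and obtain
\begin{equation}\label{realgroup}
\|e^{-i\tau A(U,\omega)}\|\leq C\jp\tau^m .
\end{equation}
By compactness, there is $\delta>0$ such that \eqref{realgroup} holds, with a single constant $C\geq1$, for all real $U$ with $\dist(U,\cC)\leq3\delta$.

\medskip\noindent\textbf{Complex columns.} Let $U=U_1+iU_2$ with $\dist(U,\cC)\leq\delta$ and $U_2\neq0$. The function
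\[
\zeta\longmapsto\log\Big\|\exp\Big(-i\tau A\Big(U_1+2\delta\zeta\frac{U_2}{\|U_2\|},\omega\Big)\Big)\Big\|
\]
is subharmonic on the upper half of the unit disc. It is at most $\log(C\jp\tau^m)$ on the diameter, by \eqref{realgroup}. It is at most $C\tau$ on the arc, since $A$ is bounded there. The harmonic measure of the arc at a point $i\eta$ is $\frac4\pi\arctan\eta\leq2\eta$. Evaluating at $\eta=\|U_2\|/(2\delta)$ gives \eqref{group}. \hfill$\square$

\section{Gevrey estimates}\label{sec:gev}

Throughout this section, $\cC$, $\delta$ and $C_0$ are as in Proposition \ref{prop:group}. Theorem \ref{thm:wp} will follow from a stability estimate in which the radius of analyticity decreases at a rate proportional to itself.

\begin{proposition}[Stability in a shrinking strip]\label{prop:stab}
There is an integer $N$, depending only on $k$, with the following property. For every $\Lambda\geq1$ there is $\eps_*>0$ such that the statement below holds for $0<\eps\leq\eps_*$ and $0<T\leq1$, with
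\[
K:=C_0\Lambda+1,\qquad \lambda(t):=\eps e^{-Kt}.
\]
Let $U$ be a real function on $[0,T]\times\TT^d$, Lipschitz in time, such that
\begin{equation}\label{background}
[U(t)]_{\lambda(t)}+[\pa_tU(t)]_{\lambda(t)}\leq\Lambda,\qquad \dist(U(t,x),\cC)\leq\delta/2 .
\end{equation}
Let $V^\ini$ and $F$ be real, with $\sup_t\|F(t)\|_{\lambda(t),2,1}<\infty$ and
\[
\mathfrak e:=\|V^\ini\|_{\eps,2,1}+\int_0^T\|F(t)\|_{\lambda(t),2,1}\ud t\leq\exp(-2\eps^{-N}).
\]
Then the problem
\begin{equation}\label{eqV}
\pa_tV+\cN(U+V)-\cN(U)=F,\qquad V(0)=V^\ini,
\end{equation}
has a real solution on $[0,T]$ satisfying
\begin{equation}\label{stab}
\|V(t)\|_{\lambda(t),2,1}\leq\exp(\eps^{-N})\,\mathfrak e .
\end{equation}
Moreover, \eqref{stab} holds for every $C^1$ solution whose Fourier support in $x$ lies in a fixed finite set.
\end{proposition}

\subsection{Preliminary inequalities}

In this subsection and the next, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\TT^d;X_\CC)$, and $H^\sigma$ stands for $H^\sigma(\TT^d;X_\CC)$.

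Let $Q$ be a bounded bilinear map on $X_\CC$. The triangle inequality and the scalar product rule in dimension $d\leq2$ give, uniformly in $\lambda\geq0$,
\begin{equation}\label{product}
\|Q(V,\tilde V)\|_{\lambda,\sigma,1}\lesssim\|V\|_{\lambda,2,1}\|\tilde V\|_{\lambda,\sigma,1},\qquad 0\leq\sigma\leq2 .
\end{equation}

Set $\omega_\eta:=\eta/|\eta|$ for $\eta\neq0$, and $\omega_0:=e_1$. A \emph{symbol} is a function $b(x,\omega)$ of $x\in\TT^d$ and of a unit vector $\omega$, with values in the bounded operators on $X_\CC$. We define
\[
\Op(b)W:=\sum_\eta e^{i\eta\cdot x}\,b(x,\omega_\eta)\hat W(\eta),\qquad
\sy b:=\sum_{\ell\in\ZZ^d}\jp\ell\,\|\hat b(\ell,\cdot)\|_{\mathrm{Lip}},
\]
where the Lipschitz norm in $\omega$ includes the supremum norm. Since $d\leq2$, the norm $\sy b$ is controlled by four derivatives in $x$ and one in $\omega$.

\begin{lemma}[Symbolic calculus]\label{lem:calc}
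The operator $\Op(b)$ has norm at most $C\sy b$ on $H^\sigma$ for $|\sigma|\leq1$. The following bounds hold in operator norm on $L^2$:
\begin{enumerate}
\item $\big\|[\,|D|^{1/2},\Op(b)]\big\|+\big\|[\pa_j,\Op(b)]\big\|\lesssim\sy b$;
\item $\big\|\big(\Op(b)\Op(\tilde b)-\Op(b\tilde b)\big)|D|\big\|\lesssim\sy b\sy{\tilde b}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\Op(b)$ sends the frequency $\eta$ to $\eta+\ell$ with coefficient $\hat b(\ell,\omega_\eta)$. All the bounds follow from Young's inequality for convolutions, together with
\[
\jp{\eta+\ell}^\sigma\lesssim\jp\ell\jp\eta^\sigma,\qquad
\big||\eta+\ell|^{1/2}-|\eta|^{1/2}\big|\leq|\ell|^{1/2},\qquad
|\eta|\,|\omega_{\eta+\ell}-\omega_\eta|\leq2|\ell| .
\]
For the second item, note that the coefficients of $\Op(b)\Op(\tilde b)-\Op(b\tilde b)$ are sums of the terms $\big(\hat b(\ell',\omega_{\eta+\ell})-\hat b(\ell',\omega_\eta)\big)\hat{\tilde b}(\ell,\omega_\eta)$.
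\end{proof}

Let $\cM:=\jp D^2e^{\lambda|D|}$, so that $\|\cM V\|=\|V\|_{\lambda,2,1}$. The next lemma identifies the leading part of the commutator with $\cM$ as a complex translation of the coefficients.

\begin{lemma}[Conjugation]\label{lem:conj}
Let $0\leq\lambda\leq1$ and $[U]_\lambda\leq\Lambda$, and set $U^\lambda(x,\omega):=U(x-i\lambda\omega)$. Then $\|U^\lambda(x,\omega)-U(x)\|_{X_\CC}\leq\lambda\Lambda$, and
\[
\big\|\cM A_j(U)\pa_j\cM^{-1}W-i\Op\big(A(U^\lambda,\omega)\big)|D|W\big\|\lesssim(1+\Lambda)\|W\| .
\]
\end{lemma}

\begin{proof}
We have $U^\lambda=\sum_\ell e^{i\ell\cdot x+\lambda\omega\cdot\ell}\hat U(\ell)$, which gives the first bound. Let $\hat A(\ell,\eta)$ be the Fourier coefficients of $x\mapsto A(U(x),\eta)$. The two operators send the frequency $\eta\neq0$ to $\eta+\ell$ with respective coefficients
\[
i\hat A(\ell,\eta)\,\frac{\jp{\eta+\ell}^2}{\jp\eta^2}\,e^{\lambda(|\eta+\ell|-|\eta|)}
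\qquad\text{and}\qquad
i\hat A(\ell,\eta)\,e^{\lambda\omega_\eta\cdot\ell}.
\]
Both exponents are at most $\lambda|\ell|$, and
\[
0\leq|\eta+\ell|-|\eta|-\omega_\eta\cdot\ell\leq\frac{|\ell|^2}{2|\eta|}.
\]
Hence the two scalar factors differ by at most $C\jp\ell^2e^{\lambda|\ell|}/|\eta|$. Since $\hat A(\ell,\eta)=|\eta|\hat A(\ell,\omega_\eta)$, Young's inequality concludes the proof.
\end{proof}

\subsection{Analytic estimates for perturbations}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
Constants may depend on $\Lambda$ and $\cC$, but not on $\eps$. We add $\nu\Delta_xV$, with $0\leq\nu\leq1$, to the right-hand side of \eqref{eqV}, and prove an a priori estimate that is uniform in $\nu$.

\medskip\noindent\textbf{The conjugated equation.} We have
\[
\cN(U+V)-\cN(U)=A_j(U)\pa_jV+A_j'(V)\pa_jU+LV+A_j'(V)\pa_jV .
\]
Let $W:=\cM V$ and $Y:=|D|^{1/2}W$, with $\lambda=\lambda(t)$. Since $\dot\lambda=-K\lambda$, Lemma \ref{lem:conj} and \eqref{product} give
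\begin{equation}\label{eqW}
\pa_tW=\Op(B)|D|W+\nu\Delta_xW+F_1+F_2+\cM F,\qquad B:=-iA(U^\lambda,\omega)-K\lambda,
\end{equation}
where $F_2:=-\cM(A_j'(V)\pa_jV)$ and
\begin{equation}\label{F12}
\|F_1\|\lesssim\|W\|,\qquad \|F_2\|_{H^{-1/2}}\lesssim\|W\|\,\|W\|_{H^{1/2}} .
\end{equation}
We assume for now that $W\in L^2_tH^1$ and $\pa_tW\in L^2_tH^{-1}$, which justifies the computations below.

\medskip\noindent\textbf{The energy.} Let $E_\tau:=e^{\tau B}$. If $\eps\Lambda\leq\delta/2$, then $\dist(U^\lambda,\cC)\leq\delta$ and $\|\im U^\lambda\|_X\leq\lambda\Lambda$. By Proposition \ref{prop:group} and the choice of $K$,
\[
\|E_\tau(t,x,\omega)\|\leq C_0\jp\tau^me^{-\lambda\tau}.
\]
This is where the decrease of the radius compensates the commutator.

By \eqref{background}, the derivatives of $B$ of order at most four in $x$, one in $\omega$ and one in $t$ are bounded. By the formula $\pa E_\tau=\int_0^\tau E_{\tau-\tau'}(\pa B)E_{\tau'}\ud\tau'$, each derivative of $E_\tau$ costs a factor $\jp\tau^{m+1}$. Since $\pa_\tau E_\tau=E_\tau B$, we obtain
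\[
p(\tau):=\sy{E_\tau}+\sy{\pa_tE_\tau}+\sy{\pa_\tau E_\tau}\lesssim\jp\tau^{7m+6}e^{-\lambda\tau}.
\]
Thus $\int_0^\infty p(\tau)^2\ud\tau\lesssim\eps^{-n}$ with $n:=14m+13$. Define
\[
\cE[W]:=\int_0^\infty\|\Op(E_\tau)W\|^2\ud\tau .
\]
We have $\sy{E_\tau-I}\lesssim\tau$, so $\|\Op(E_\tau)W\|\geq\frac12\|W\|$ for $\tau$ in a fixed interval $[0,\tau_0]$. Therefore
\begin{equation}\label{equiv}
c\|W\|^2\leq\cE[W]\leq C\eps^{-n}\|W\|^2 .
\end{equation}

\noindent\textbf{Estimation of the principal term.} We apply the second item of Lemma \ref{lem:calc} to $E_\tau$ and $B$. We then commute $|D|^{1/2}$ twice, using the first item. This gives
\[
\big\langle\Op(E_\tau)\Op(B)|D|W,\Op(E_\tau)W\big\rangle
=\big\langle\Op(\pa_\tau E_\tau)Y,\Op(E_\tau)Y\big\rangle+O\big(p(\tau)^2\|W\|(\|W\|+\|Y\|)\big).
\]
Twice the real part of the first term on the right is $\pa_\tau\|\Op(E_\tau)Y\|^2$. Its integral over $(0,\infty)$ equals $-\|Y\|^2$.

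\medskip\noindent\textbf{Estimation of the other terms.} By integration by parts, Lemma \ref{lem:calc} and \eqref{equiv}, the viscous term contributes to $\frac{\mathrm d}{\mathrm dt}\cE[W]$ at most
\[
-2\nu\sum_j\cE[\pa_jW]+C\nu\eps^{-n}\|\nabla W\|\|W\|\leq C\eps^{-2n}\|W\|^2 .
\]
The terms containing $\pa_tE_\tau$ or $F_1$ contribute $O(\eps^{-n}\|W\|^2)$. By \eqref{F12} and the boundedness of $\Op(E_\tau)$ on $H^{\pm1/2}$, the term $F_2$ contributes $O\big(\eps^{-n}\|W\|(\|W\|^2+\|Y\|^2)\big)$. Summing and using Young's inequality, we find
\[
\frac{\mathrm d}{\mathrm dt}\cE[W]+\frac12\|Y\|^2\leq C\eps^{-2n}\|W\|\big(\|W\|+\|\cM F\|\big)+C_1\eps^{-n}\|W\|\big(\|W\|^2+\|Y\|^2\big).
\]
As long as $C_1\eps^{-n}\|W\|\leq\frac12$, the last term is absorbed. Gronwall's lemma and \eqref{equiv} then give
\[
\|W(t)\|\leq C\eps^{-2n}\exp(C\eps^{-2n})\,\mathfrak e\leq\exp(\eps^{-N})\,\mathfrak e,\qquad N:=2n+1,
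\]
for small $\eps$. The right-hand side is at most $\exp(-\eps^{-N})$, so the smallness condition persists by continuity. This proves \eqref{stab}, and the last claim of the proposition is the case $\nu=0$.

\medskip\noindent\textbf{Existence.} For $\nu>0$, equation \eqref{eqW} is a semilinear heat equation. By Lemma \ref{lem:calc} and \eqref{product} with $\sigma=1$, its nonlinearity is Lipschitz from bounded sets of $L^2$ to $H^{-1}$. It thus has a real local solution with the regularity assumed above, which can be continued while $\|W\|$ stays bounded. By \eqref{stab}, the solution exists on $[0,T]$.

The corresponding functions $V^\nu$ and $\pa_tV^\nu$ are bounded in $L^\infty_tC^2(\TT^d;X)$, uniformly in $\nu$. The embedding of $H^k$ in the piecewise continuous functions is compact. Hence, along a sequence $\nu\to0$, $V^\nu$ and $\nabla_xV^\nu$ converge uniformly in $(t,x,r)$. The limit solves \eqref{eqV}, and it satisfies \eqref{stab} by weak lower semicontinuity.
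\end{proof}

\subsection{Proof of the main results}

\noindent\textbf{Proof of Theorem \ref{thm:wp}.} We take $s_*:=N/(N+1)$. For $s>s_*$ we then have
\begin{equation}\label{gap}
R^{N(1-s)}=o(R^s)\qquad\text{as }R\to\infty .
\end{equation}
Let $\cC:=U^\ini(\TT^d)$, which is a compact subset of $\cS^\circ$. Let $\cV$ be a ball around $U^\ini$ in $\cG^s_a$, so small that its elements take values within $\delta/8$ of $\cC$. From now on $U^\ini$ denotes any element of $\cV$, and all constants are uniform on $\cV$.

\medskip\noindent\emph{Construction.} For a large $R_0$ to be chosen, let
\[
R_j:=2^jR_0,\qquad \eps_j:=\frac a4R_j^{s-1},\qquad U_0:=P_{R_0}U^\ini .
\]
For $|\xi|\leq2R_j$ we have $\eps_j|\xi|\leq\frac a2|\xi|^s$. Hence there is $\Lambda\geq1$, independent of $R_0$, such that
\[
[U_0]_{\eps_0}+[\cN(U_0)]_{\eps_0}\leq\Lambda-1 .
\]
This fixes $K$ and the radii $\lambda_j(t):=\eps_je^{-Kt}$. For large $R_0$, the function $U_0$ takes values within $\delta/4$ of $\cC$. We set $T:=\exp(-aR_0^s)$.

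We construct by induction solutions $U_j$ of \eqref{H} on $[0,T]$, for $j\geq1$, with data $P_{R_j}U^\ini$ and satisfying \eqref{background} with radius $\lambda_j$. The time-independent function $U_0$ satisfies \eqref{background} with radius $\lambda_0$, and it starts the induction. Given $U_j$, we apply Proposition \ref{prop:stab} with $\eps=\eps_j$ and
\[
V^\ini=(P_{R_{j+1}}-P_{R_j})U^\ini,\qquad F=F_j:=-\pa_tU_j-\cN(U_j).
\]
Here $F_0=-\cN(U_0)$ and $F_j=0$ for $j\geq1$. We have $\|V^\ini\|_{\eps_j,2,1}\lesssim R_j^2\exp(-\frac a2R_j^s)$, and the source contributes at most $\Lambda T$ when $j=0$. So $\mathfrak e\leq\exp(-\frac a3R_j^s)$ for large $R_0$. By \eqref{gap}, the proposition applies and gives $V_j$ with
\begin{equation}\label{Vj}
\|V_j(t)\|_{\lambda_j(t),2,1}\leq\exp\Big(-\frac a4R_j^s\Big).
\end{equation}
The function $U_{j+1}:=U_j+V_j$ solves \eqref{H} with datum $P_{R_{j+1}}U^\ini$.

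It remains to check \eqref{background}. By \eqref{eqV} and \eqref{product}, we have $\|\pa_tV_j-F_j\|_{\lambda_j,1,1}\lesssim\|V_j\|_{\lambda_j,2,1}$. Since $\lambda_{j+1}=2^{s-1}\lambda_j$, the Cauchy-Schwarz inequality gives
\[
[V_j]_{\lambda_{j+1}}+[\pa_tV_j-F_j]_{\lambda_{j+1}}\lesssim\eps_j^{-6}\exp\Big(-\frac a4R_j^s\Big).
\]
The sum of these bounds over all $j$ is at most $\min(1,\delta/8)$ if $R_0$ is large. So $U_{j+1}=U_0+\sum_{i\leq j}V_i$ satisfies \eqref{background}, and its values stay within $3\delta/8$ of $\cC$. This closes the induction.

For all $R>0$ and all $\xi$ we have $|\xi|^s\leq R^{s-1}|\xi|+R^s$. Let $a':=\frac a8e^{-K}$. Then \eqref{Vj} implies
\[
\|V_j(t)\|_{a',0,s}\leq\exp\Big(-\frac a8R_j^s\Big).
\]
Each $V_j$ is Lipschitz in time with values in $\cG^s_{a'}$. Hence $U_j$ converges in $C([0,T];\cG^s_{a'})$ to a solution $U$ with datum $U^\ini$. This solution is bounded uniformly on $\cV$, and its values stay within $3\delta/8$ of $\cC$.

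\medskip\noindent\emph{Uniqueness and H\"older continuity.} Let $\tilde U\in C([0,T'];\cG^s_{a'})$ be any solution, with $T'\leq T$ and $\tilde U(0)\in\cG^s_a$. Set $\mu:=\|\tilde U(0)-U(0)\|_{a,0,s}$. For large $R$, let $\eps:=\frac{a'}4R^{s-1}$. The function $P_RU$ satisfies \eqref{background} with a new constant $\Lambda$ that is independent of $R$. Its residual is
\[
\pa_tP_RU+\cN(P_RU)=\big(\cN(P_RU)-\cN(U)\big)+(I-P_R)\cN(U).
\]
Since $|\xi|^s$ is subadditive, $\cN(U)$ is bounded in $\cG^s_{3a'/4}$. The residual is therefore $O(\exp(-\frac{3a'}4R^s))$ in $L^2$. Its frequencies satisfy $|\xi|\leq2R$, and $2\eps R=\frac{a'}2R^s$. So it is $O(\exp(-\frac{a'}8R^s))$ in the norm $\|\cdot\|_{\eps,2,1}$. The same holds for the residual of $P_R\tilde U$.

Thus $V:=P_R(\tilde U-U)$ solves \eqref{eqV} around $P_RU$, with $\mathfrak e\lesssim\mu+\exp(-\frac{a'}8R^s)$. If $\mu\leq\exp(-\frac{a'}8R^s)$ and $R$ is large, the last claim of Proposition \ref{prop:stab} applies, by \eqref{gap}. Adding the frequencies $|\xi|>R$, we get
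\[
\sup_{t\leq T'}\|\tilde U(t)-U(t)\|_{H^2(\TT^d;X)}\lesssim\exp\Big(CR^{N(1-s)}-\frac{a'}8R^s\Big).
\]
If $\mu=0$, we let $R\to\infty$ and obtain uniqueness. If $\mu>0$ is small, we choose $R$ with $\exp(-\frac{a'}8R^s)=\mu$, and \eqref{gap} gives \eqref{holder} for every $\alpha<1$. For larger $\mu$, \eqref{holder} follows from the uniform bound on the solutions. \hfill$\square$

\bigskip\noindent\textbf{Proof of Theorem \ref{thm:ip}.} Suppose that the conditions of Definition \ref{def:wp} hold.

\medskip\noindent\emph{An unstable analytic solution.} There are columns arbitrarily close to $U^\ini(x_0)$ that have $\inf h>0$ and are not stable. By truncating $U^\ini$ and adding a small function of $r$ alone, we find a trigonometric polynomial $U_*^\ini$ in the interior of $\cV$ with $U_*^\ini(x_0)\notin\cS$. The Cauchy-Kovalevskaya theorem for Banach-valued unknowns \cite{Nir} gives a solution $U_*$ with this datum, analytic in $(t,x)$ near $\{0\}\times\TT^d$. By uniqueness, it coincides for short times with the solution of Definition \ref{def:wp}.

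By Lemma \ref{lem:red}, for some $\xi\neq0$ the operator $A(U_*^\ini(x_0),\xi)$ has an isolated eigenvalue in the upper half-plane. This property is stable under small changes of $\xi$, and $A$ is homogeneous in $\xi$. We may therefore take $\xi=\ell\in\ZZ^d$.

Let $\Gamma\subset\{\im z>0\}$ be a small circle around this eigenvalue. Choose $T'>0$ and a closed ball $\mathcal B$ centered at $x_0$ such that $\Gamma$ lies in the resolvent set of $A_*:=A(U_*(t,x),\ell)$ for all $(t,x)\in[0,T']\times\mathcal B$. Let $\Pi(x)$ be the Riesz projector of $\Gamma$ at $t=0$. Pick $\varphi\in X_\CC$ and $\varphi'$ in the dual space such that, after shrinking $\mathcal B$,
\[
\re\,(\varphi',\Pi(x)\varphi)\geq\tfrac12\qquad\text{on }\mathcal B .
\]
Here $(\cdot,\cdot)$ is the bilinear duality pairing.

\medskip\noindent\emph{Approximate solutions of the transposed equation.} Let
\[
\cL V:=\pa_tV+A_j(U_*)\pa_jV+A_j'(V)\pa_jU_*+LV,
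\]
and let $\cL^{\mathsf t}$ be its formal transpose. Fix $s<s''<s'<1$. Let $\chi\geq0$ be a nonzero $\frac1{s'}$-Gevrey function supported in the interior of $\mathcal B$. For $z\in\Gamma$, define
\[
\psi_0:=\chi\,(A_*^{\mathsf t}-z)^{-1}\varphi',\qquad \psi_{j+1}:=i(A_*^{\mathsf t}-z)^{-1}\cL^{\mathsf t}\psi_j .
\]
To estimate these functions, we use the submultiplicative norms
\[
|\psi|_b:=\sum_{\beta\in\mathbb N^{1+d}}b^{|\beta|}(|\beta|!)^{-1/s'}\sup_{[0,T']\times\mathcal B}\|\pa_{t,x}^\beta\psi\| .
\]
For some $b_0>0$, the norm $|\cdot|_{b_0}$ is finite on $\chi$ and on all the coefficients, uniformly in $z\in\Gamma$. A first derivative satisfies $|\pa\psi|_{b'}\leq C(b-b')^{-1/s'}|\psi|_b$ for $\frac{b_0}2\leq b'<b\leq b_0$. Taking $j$ steps of size $b_0/(2j)$, we obtain
\begin{equation}\label{psij}
\sup\|\psi_j\|+\sup\|\cL^{\mathsf t}\psi_{j-1}\|\leq C\big(C_2\,j^{1/s'}\big)^j,\qquad j\geq1 .
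\end{equation}
For a large integer $n$, let $J:=\lfloor(n/(eC_2))^{s'}\rfloor-1$ and
\[
\Psi:=\oint_\Gamma e^{in(zt-\ell\cdot x)}\sum_{j=0}^Jn^{-j}\psi_j\ud z .
\]
Conjugating $\cL^{\mathsf t}$ by the exponential gives $in(A_*^{\mathsf t}-z)+\cL^{\mathsf t}$. The sum then telescopes:
\[
\cL^{\mathsf t}\Psi=\oint_\Gamma e^{in(zt-\ell\cdot x)}\big(in\chi\varphi'+n^{-J}\cL^{\mathsf t}\psi_J\big)\ud z .
\]
The first term is entire in $z$, so its integral vanishes. By \eqref{psij} and the choice of $J$, we have $\sum_{1\leq j\leq J}n^{-j}\|\psi_j\|=O(1/n)$ and $n^{-J}\|\cL^{\mathsf t}\psi_J\|\lesssim ne^{-J}$. Since $\im z\geq c>0$ on $\Gamma$, we get, uniformly in $(t,x)$,
\[
\|\Psi\|\lesssim1,\qquad \|\Psi(T')\|+\|\cL^{\mathsf t}\Psi\|\lesssim e^{-cn^{s'}},\qquad
\Psi(0)=-2\pi i\,e^{-in\ell\cdot x}\chi\,\Pi^{\mathsf t}\varphi'+O(1/n).
\]

\noindent\emph{Conclusion.} Let $\mu_n:=\exp(-n^{s''})$ and $V(0):=\mu_n\re(e^{in\ell\cdot x}\varphi)$. Then $\|V(0)\|_{a,0,s}\lesssim\mu_ne^{Cn^s}$, which tends to $0$. Let $U_*+V$ be the solution with datum $U_*^\ini+V(0)\in\cV$. It satisfies $\cL V=-A_j'(V)\pa_jV$. By \eqref{holder}, $\sup_t\|V\|_{H^2(\TT^d;X)}\lesssim\mu_n^\alpha e^{Cn^s}$. Green's formula gives
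\[
\int(\Psi(0),V(0))\ud x=\int(\Psi(T'),V(T'))\ud x+\int_0^{T'}\!\!\int\Big[(\cL^{\mathsf t}\Psi,V)-(\Psi,\cL V)\Big]\ud x\ud t .
\]
By the Riemann-Lebesgue lemma and the choice of $\varphi$ and $\varphi'$, the left-hand side has modulus at least $c\mu_n$ for large $n$. The right-hand side is
\[
O\big(e^{-cn^{s'}}\mu_n^\alpha e^{Cn^s}+\mu_n^{2\alpha}e^{Cn^s}\big)=o(\mu_n),
\]
because $s<s''<s'$ and $2\alpha>1$. This is a contradiction. \hfill$\square$

\appendix
\section{Appendix}

\subsection{Proof of Theorem \ref{thm:ex}}

In both parts $\varrho'<0$, and $H^k\subset C^2$. Suppose that $\theta=q_z\cK\theta$ with $\theta\neq0$ and $y=\im z>0$. The function $\psi:=\cK\theta$ is not zero, and $\psi'=\varrho'\int_0^r\theta$. With $\mathsf n:=-\varrho'$, we obtain the Taylor-Goldstein problem
\begin{equation}\label{TG}
\Big(\frac{\psi'}{\mathsf n}\Big)'+\frac{h\,\psi}{\varrho\,(w-z)^2}=0,\qquad \psi'(0)=0,\qquad \frac{\psi'(1)}{\mathsf n(1)}=-\frac{\psi(1)}{\varrho(1)} .
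\end{equation}

\noindent\textbf{1.} We repeat Howard's argument \cite{How}. Writing $\psi=(w-z)^{1/2}\phi$, we find
\[
\Big(\frac{(w-z)\phi'}{\mathsf n}\Big)'+\Big(\frac{w'}{2\mathsf n}\Big)'\phi+\Big(\frac h\varrho-\frac{w'^2}{4\mathsf n}\Big)\frac\phi{w-z}=0 .
\]
We multiply by $\bar\phi$, integrate, take the imaginary part and divide by $y$. The boundary conditions give
\[
\frac{|\phi(1)|^2}{\varrho(1)}+\int_0^1\frac{|\phi'|^2}{\mathsf n}+\int_0^1\Big(\frac h\varrho-\frac{w'^2}{4\mathsf n}\Big)\frac{|\phi|^2}{|w-z|^2}=0 .
\]
This is impossible if $\varrho w'^2<4\mathsf nh$. The hypothesis of part 1 implies this inequality for every $\omega$, and it defines an open subset of $X$.

\medskip\noindent\textbf{2.} We show that, for small $\beta$, every column with
\[
\|h-1\|_{C^2}+\|\beta^{-1/2}u-\gamma re_1\|_{C^2}\leq\beta
\]
is stable. Constants may depend on $\gamma$. After dividing $w$ and $z$ by $\sqrt\beta$, we have $w=\gamma\omega_1r+O(\beta)$ in $C^2$, and \eqref{TG} becomes
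\[
\psi''+\frac{j\,\psi}{(w-z)^2}=0,\qquad \psi'(0)=0,\qquad \psi'(1)=-\frac{\beta}{1-\beta}\psi(1),
\]
where $j:=h/\varrho=1+O(\beta)$ in $C^1$. If $|\gamma\omega_1|\leq1$, then $w'^2<4j$ and the argument of part 1 applies. Otherwise, using the symmetry $(w,z,\psi)\to(-w,-\bar z,\bar\psi)$, we may assume that $\frac12\leq w'\leq\gamma+1$. Let $x_0:=w(0)$ and $x_1:=w(1)$.

\medskip\noindent\emph{Location of $z$.} This is Howard's semicircle argument. An integration by parts gives
\[
\int_0^1(w-z)^2\frac{|\psi''|^2}{j}=\int_0^1|\psi'|^2+\frac\beta{1-\beta}|\psi(1)|^2>0 .
\]
Consider the probability measure proportional to $|\psi''|^2j^{-1}\ud r$. For this measure, $w$ has mean $\re z$ and variance larger than $y^2$. The variance is at most $(x_1-\re z)(\re z-x_0)$. So $z$ lies in the half-disc with diameter $[x_0,x_1]$. With $\arg(x-z)\in(-\pi,0)$, it follows that
\[
t:=\log(x_1-z)-\log(x_0-z)\qquad\text{satisfies}\qquad \frac\pi2\leq\im t<\pi .
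\]

\noindent\emph{Freezing the Richardson number.} We use $x=w(r)$ as the variable. Let $J:=j/w'^2$ and $J_0:=J(\re z)$. Then $c\leq J_0\leq5$ and $|J(x)-J_0|\lesssim\beta|x-z|$. The vector $Z:=(\psi,(x-z)\psi_x)$ satisfies
\[
Z_x=\Big(\frac{\frac12I+B_0}{x-z}+O(\beta)\Big)Z,\qquad
B_0:=\begin{pmatrix}-\frac12&1\\-J_0&\frac12\end{pmatrix},\qquad B_0^2=\nu^2I,\quad \nu^2:=\frac14-J_0 .
\]
Let $\Theta(x):=(x-z)^{B_0}$. Since $|\re\nu|$ stays below $\frac12$ by a fixed amount, $\|\Theta(x)^{\pm1}\|\lesssim|x-z|^{-1/2+c'}$ for some $c'>0$. Hence $\|\Theta\|\|\Theta^{-1}\|$ has a bounded integral over $[x_0,x_1]$. We normalize $Z(x_0)=(1,0)$. Variation of constants gives
\[
e^{-t/2}Z(x_1)=\Theta(x_1)\big(I+O(\beta)\big)\Theta(x_0)^{-1}Z(x_0).
\]
One of the points $x_0,x_1$ is at distance at least $\frac14$ from $z$, and $\Theta^{\pm1}$ is bounded at that point. Therefore $\|\Theta(x_1)\|\|\Theta(x_0)^{-1}\|\lesssim\|e^{tB_0}\|$, where
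\[
\Theta(x_1)\Theta(x_0)^{-1}=e^{tB_0}=\cosh(\nu t)I+SB_0,\qquad S:=\frac{\sinh(\nu t)}\nu .
\]

We claim that $|S|\geq1$. If $\nu\in(0,\frac12)$, then $|\sinh(\nu t)|\geq\sin(\nu\im t)\geq\nu$. If $\nu$ is imaginary, then $|\sinh(\nu t)|\geq\sinh(|\nu|\im t)\geq|\nu|$. If $\nu=0$, then $S=t$. This proves the claim.

Since $|\cosh(\nu t)|\leq1+|\nu||S|$, we deduce that $\|e^{tB_0}\|\lesssim|S|$. The two components of $e^{-t/2}Z(x_1)$ are thus $O(|S|)$ and $-J_0S+O(\beta|S|)$. The boundary condition at $x_1$ says that the second component is $O(\beta)$ times the first. Hence $J_0=O(\beta)$, which is false for small $\beta$.

Finally, the Richardson number of the column in the statement is $1/(\gamma^2\varrho)<2\gamma^{-2}$. \hfill$\square$

\begin{remark}
Unstable columns also exist for the densities $\varrho=1-\beta r$. Take first $\varrho=h=1$, and $w=\pm\frac12$ on the two halves of $[0,1]$. Then $\cK$ has rank one, and
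\[
\Delta(q_{iy})=1-\frac{\frac14-y^2}{(\frac14+y^2)^2}
\]
changes sign on $(0,\infty)$. By Hurwitz's theorem, this zero persists when the jump of $w$ is smoothed over a thin region and $\beta$ is small. So both Theorem \ref{thm:wp} and Theorem \ref{thm:ip} apply to stably stratified flows with $\inf\mathrm{Ri}<\frac14$.
\end{remark}

\end{document}
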